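\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Random-like intermediate states in graph coloring,\\ and a proof of the Alon--Kim conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harris \& Srinivasan showed that the intermediate states of the Moser--Tardos (``MT'') algorithm resemble random ones, with bounds that do not depend on the size of the instance. We prove a similar statement for a coloring process that alternates between drawing from the MT-distribution and removing maximum-weight independent sets. The result is a general rounding theorem: degree conditions that force a fractional coloring also force an ordinary coloring with asymptotically the same number of colors.

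As the main application, we prove the conjecture of Alon \& Kim (1997). If a $k$-uniform hypergraph has maximum degree $D$, and any two of its edges share at most $t$ vertices, then its chromatic index is at most $(t-1+1/t+o(1))D$. We also prove an asymptotic form of the Strong Coloring Conjecture: adding disjoint cliques of size $2\Delta$ to a graph of maximum degree $\Delta$ gives a $(2+o(1))\Delta$-colorable graph. In both cases the colorings come from a distribution of nearly maximum min-entropy.
\end{abstract}

\noindent\textbf{Key words and phrases:} Lov\'asz Local Lemma, MT-distribution, fractional coloring, chromatic index, strong coloring, combinatorial enumeration.

\section{Introduction}

Several conjectures in graph coloring have fractional versions that were proved long ago. There is a natural way to attempt the integral versions. One samples a few color classes from a fractional coloring, deletes them, checks that all degrees have dropped in proportion, and repeats. A union bound can do the checking when the graph is not too large compared to its degrees.

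For larger graphs one would like to use the Lov\'asz Local Lemma (LLL). However, a fractional coloring is a distribution on independent sets of the \emph{whole} graph, and it may have strong correlations at all distances. Kahn \cite{kahn-multi} overcame this for edge-colorings of multigraphs by using correlation decay for random matchings. We show that no such property is needed.

Our setting is a finite graph $\Gamma$ on vertex set $V$, together with a finite family $\cS$ of subsets of $V$. Each $S\in\cS$ has a \emph{capacity} $c_S>0$. We call $Z\subseteq V$ \emph{$m$-balanced} if $|Z\cap S|\le c_S m$ for all $S\in\cS$. We write $\chi_f$ for the fractional chromatic number. By LP duality, $\chi_f\le m$ means that, for all nonnegative vertex weights, some independent set carries at least a $1/m$ fraction of the weight.

\begin{theorem}\label{thm:main}
For all $C,m_0\ge1$ and $\epsilon>0$, the following holds for all sufficiently large integers $d$. Suppose that:
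\begin{enumerate}
\item[(A1)] $\Gamma$ has maximum degree less than $Cd$, each vertex lies in at most $Cd$ members of $\cS$, and all capacities lie in $[1/C,C]$;
\item[(A2)] $V$ is $d$-balanced;
\item[(A3)] $\chi_f(\Gamma[Z])\le m$ for every even integer $m\ge m_0$ and every $m$-balanced set $Z$.
\end{enumerate}
Then $\chi(\Gamma)\le(1+\epsilon)d$.
\end{theorem}

The threshold for $d$ does not depend on $|V|$. The theorem has the following consequences.

\smallskip\noindent\textbf{(a) The Alon--Kim conjecture.}
Hypergraphs here may have repeated edges. A hypergraph is \emph{$t$-simple} if any two edges share at most $t$ vertices. Its \emph{chromatic index} $\chi'$ is the least number of matchings that cover its edges. Alon \& Kim \cite{alon-kim} conjectured the following statement.

\begin{theorem}\label{thm:ak}
Let $k\ge t\ge1$ and $\epsilon>0$. For all sufficiently large $D$, every $k$-uniform $t$-simple hypergraph $H$ of maximum degree at most $D$ satisfies
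$$\chi'(H)\le (t-1+1/t+\epsilon)D.$$
\end{theorem}

The constant is best possible whenever there is a projective plane of order $t-1$: repeat each line $\lfloor D/t\rfloor$ times, and give each copy $k-t$ private vertices. The case $t=1$ follows from the theorem of Pippenger \& Spencer \cite{ps}, and the case $k=t=2$ from that of Shannon \cite{shannon}. Alon \& Kim proved their conjecture for intersecting hypergraphs. For $t=k$, where $t$-simplicity is no restriction, the fractional version is due to F\"uredi, Kahn \& Seymour \cite{fks}. To our knowledge, no case with $t\ge3$ was known; see \cite{survey} for a survey. We do not prove Kahn's conjecture that $\chi'$ is asymptotic to its fractional relaxation for \emph{every} hypergraph of bounded edge size.

\smallskip\noindent\textbf{(b) Strong coloring.}
The Strong Coloring Conjecture (see \cite{abz}) asserts that a graph of maximum degree $\Delta$ remains $2\Delta$-colorable after disjoint cliques of size $2\Delta$ are added. Alon \cite{alon} showed that $O(\Delta)$ colors suffice. Haxell improved this to $3\Delta-1$ \cite{haxell1} and then to $(11/4+o(1))\Delta$ \cite{haxell2}. Aharoni, Berger \& Ziv \cite{abz} proved the fractional version. Lo \& Sanhueza-Matamala \cite{lo} obtained $(2+o(1))\Delta$ when $\Delta$ is linear in the number of vertices.

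\begin{theorem}\label{thm:strong}
Let $\epsilon>0$ and let $b$ be sufficiently large. Suppose $G$ has maximum degree at most $b/2$, and its vertices are partitioned into blocks of size at most $b$. Then $G$ has a proper coloring with at most $(1+\epsilon)b$ colors in which no color is repeated within a block.
\end{theorem}

The earlier bounds allow the blocks to be as large as the number of colors, while we need $o(b)$ spare colors. So Theorem~\ref{thm:strong} gives the conjectured number of colors asymptotically, but it does not bound the strong chromatic number itself.

\smallskip\noindent\textbf{(c) Entropy and enumeration.}
Our coloring has min-entropy at least $|V|(\ln d-3\ln\ln d)$. In particular, there are $d^{(1-o(1))|V|}$ colorings as in Theorem~\ref{thm:main}.

\subsection{Technical overview}

Our analysis has a parallel in the work of Harris \& Srinivasan \cite{hs}, which builds on \cite{mt,hss}. The MT algorithm makes many dependent choices. They show that its intermediate states nevertheless obey nearly the same one-sided bounds as a fresh random sample. The certificate for this is a weighting function that satisfies a local inequality, so the size of the instance plays no role.

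We prove a statement of this kind for the set $R$ of uncolored vertices in the following process.
\begin{enumerate}
\item[1.] Compute a weighting function certifying that $R$ is random-like, and derive from it a \emph{price} for each vertex.
\item[2.] Draw disjoint sparse sets $Z_1,\dots,Z_M\subseteq R$ from an MT-distribution.
\item[3.] In each $Z_a$, choose an independent set of maximum price. Give it a new color and remove it from $R$. Return to step 1.
\end{enumerate}

Witness trees do not apply to step 3, which is a global optimization. In their place we use a functional inequality, whose optimality conditions supply the weighting function. A single round may fail to shrink a given set $S\cap R$. However, the inequality can only be endangered by a family of sets with very small boundary. Such a family does shrink on average, since otherwise an independent set of step 3 could be improved inside it. Step 2 ensures that this argument survives the sampling, for all such families at once. We make no claim of efficiency for step 3.

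Several tools come from elsewhere. The prices are a form of multiplicative weights, and the certificate is a form of the Schur test. We apply the LLL to all connected families, as Bilu \& Linial \cite{bl} do. We describe sets by short fingerprints, following Kleitman \& Winston \cite{kw}.

\subsection{Outline}

Section~\ref{sec:states} recalls the MT-distribution and defines our random-like states. Section~\ref{sec:sample} constructs the sets $Z_a$. Section~\ref{sec:round} analyzes one round and proves Theorem~\ref{thm:main}. Section~\ref{sec:strong} treats strong coloring. Section~\ref{sec:ak} proves the fractional version of the Alon--Kim conjecture and deduces Theorem~\ref{thm:ak}. Section~\ref{sec:entropy} gives the entropy bound.

\section{The MT-distribution and random-like states}\label{sec:states}

Let $\Omega$ be a product distribution on finitely many variables, and let $\mathcal B$ be a finite set of bad events. Write $B\sim E$ if the events $B,E$ involve a common variable. Given $\mu:\mathcal B\to[0,\infty)$, put
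$$\theta(E)=P_\Omega(E)\exp\Bigl(\sum_{B\in\mathcal B:\,B\sim E}\mu(B)\Bigr).$$

\begin{theorem}[\cite{mt,hss}; see {\cite[Theorem 1.1 and Proposition 2.5]{hs}}]\label{thm:mt}
If $\mu(B)\ge\theta(B)$ for all $B\in\mathcal B$, then the MT algorithm terminates with probability one. Its output avoids all bad events, and it satisfies any event $E$ with probability at most $\theta(E)$.
\end{theorem}

\subsection{Typical sets}

Through Section~\ref{sec:round} we assume (A1)--(A3). We may take $C$ to be an integer and $\epsilon\le1$. Asymptotic notation refers to $d\to\infty$, with constants depending only on $C$ and $\epsilon$. Set
$$\eta=\frac{\epsilon}{10C},\qquad \ell=2\lceil\ln^2d\rceil,\qquad p=\ell+1,\qquad M=\lceil d/\ell^{24}\rceil .$$
We add every closed neighborhood of $\Gamma$ to $\cS$, with capacity $C$. This preserves (A2) and (A3). Each vertex now lies in at most $2Cd$ members of $\cS$.

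For $r>0$ and $z\in[0,\infty)^V$, write $|z|=\sum_u z_u$ and define
$$
\Phi_r(z)=\frac1{d^2}\sum_{S\in\cS}(c_Sr)^{-\ell}\Bigl(\sum_{u\in S}z_u^{1/p}\Bigr)^p,
\qquad
\Psi(z)=\frac1{2Cd}\sum_{uv\in E(\Gamma)}\sqrt{z_uz_v}.
$$
By the AM--GM inequality, $\Psi(z)\le|z|/4$.

\begin{definition}
A set $R\subseteq V$ is \emph{$r$-typical} if $\Phi_r(z)+\Psi(z)\le|z|$ for all $z\ge0$ supported on $R$.
\end{definition}

Since $d^{2/\ell}=1+o(1)$, the next result says that an $r$-typical set obeys the bounds expected of a random subset of density $r/d$.

\begin{proposition}\label{prop:typical}
The set $V$ is $d$-typical. Every $r$-typical set is $(d^{2/\ell}r)$-balanced.
\end{proposition}
\begin{proof}
By H\"older's inequality, $(\sum_{u\in S}z_u^{1/p})^p\le|S|^\ell\sum_{u\in S}z_u$. So (A2) gives $\Phi_d(z)\le 2C|z|/d$, which proves the first claim. For the second, let $R$ be $r$-typical and let $z$ be the indicator of $S\cap R$. Then $d^{-2}(c_Sr)^{-\ell}|S\cap R|^{\ell+1}\le|S\cap R|$.
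\end{proof}

\subsection{A weighting function for intermediate states}

Fix $r\in[\eta d,d]$ and an $r$-typical set $R$. Until Section~\ref{sec:finish} we work in $\Gamma[R]$: we replace each $S$ by $S\cap R$ and ignore the empty ones. Given positive weights $W_u$ on $R$, define, for $u\in S$ and for edges $uv$,
$$
g_S=\sum_{u\in S}W_u^{1/p},\qquad x_{Su}=\frac{W_u^{1/p}}{g_S},\qquad
\nu_S=\frac{g_S^{\,p}}{d^2(c_Sr)^{\ell}},\qquad a_{uv}=\frac{\sqrt{W_uW_v}}{4Cd}.
$$
For each $S$, the numbers $x_{Su}$ form a probability distribution on $S$. We also have
\begin{equation}\label{eq:nux}
\nu_Sx_{Su}=d^{-2}\,W_u\,(c_Sr\,x_{Su})^{-\ell}.
\end{equation}

\begin{lemma}\label{lem:weights}
There are positive weights $W$ such that every $u\in R$ satisfies
\begin{equation}\label{eq:cert}
W_u\ \ge\ \sum_{S\ni u}\nu_Sx_{Su}+\sum_{v\in N(u)}a_{uv}.
\end{equation}
\end{lemma}
\begin{proof}
Link two vertices if they lie in a common member of $\cS$. In particular, adjacent vertices are linked. The function $\Phi_r+\Psi$ is a sum over the components of this relation, so we may treat one component.

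Let $W$ maximize the function over the vectors $z\ge0$ on this component with $|z|=1$. If $W$ is not positive, then $W_u=0<W_v$ for some $u,v$ in a common set $S$. Replace $W$ by $(1-\delta)W+\delta\mathbf 1_u$. As $\delta\to0$, the term of $S$ increases by order $\delta^{1/p}$, while every other term loses at most a $\delta$ fraction. This contradicts maximality.

So $W$ is an interior maximum, and all partial derivatives at $W$ are equal. The function is homogeneous of degree one, so by Euler's identity they equal the maximum value, which is at most $1$. The right side of (\ref{eq:cert}) is $W_u$ times the partial derivative in $z_u$.
\end{proof}

Fix these weights. Put $w_S=\nu_S/(c_Sr)$ and $S^\circ=\{u\in S: x_{Su}\le2/(c_Sr)\}$. Define
$$\pi(S,u)=\begin{cases}\nu_Sx_{Su}&\text{if }u\in S^\circ,\\0&\text{otherwise,}\end{cases}
\qquad\qquad \pi(u)=\sum_S\pi(S,u).$$
We call $\pi(u)$ the \emph{price} of $u$. We extend $\pi$ and $\nu$ to sets of arguments by summation; for instance, $\pi(S,R)\le\nu_S$. For $j\in\mathbb Z$, \emph{class $j$} is the set $V_j=\{u:2^{j-1}<\pi(u)\le2^j\}$. We write $V_{\ge j}=\bigcup_{i\ge j}V_i$.

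\begin{proposition}\label{prop:prices}
The prices have the following properties.
\begin{enumerate}
\item[(P1)] $w_S/2\le\pi(S,u)\le2w_S$ for all $u\in S^\circ$.
\item[(P2)] $\pi(u)\le W_u$, and $\sum_{S\ni u}\nu_Sx_{Su}\le\pi(u)+W_u/d$.
\item[(P3)] Each set $S^\circ$ meets $O(\ell)$ classes.
\end{enumerate}
\end{proposition}
\begin{proof}
By (\ref{eq:nux}) and (\ref{eq:cert}), $c_Sr\,x_{Su}\ge d^{-2/\ell}\ge1/2$. This gives (P1). The first part of (P2) follows from (\ref{eq:cert}). For the second, (\ref{eq:nux}) shows that each $S$ with $u\in S\setminus S^\circ$ contributes at most $d^{-2}2^{-\ell}W_u$. Finally, for $u\in S^\circ$ we have $w_S/2\le\pi(u)\le W_u\le d^22^{\ell+1}w_S$, again by (\ref{eq:nux}). This gives (P3).
\end{proof}

\section{Drawing candidates from the MT-distribution}\label{sec:sample}

Set
$$\sigma=(1-\eta)\ell/r,\qquad \rho=\sigma M=\Theta(\ell^{-23}),\qquad s=\lceil\sqrt d\rceil.$$
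Under $\Omega$, each vertex of $R$ independently receives at most one label from $\{1,\dots,M\}$, each label having probability $\sigma$. Let $Z_a$ be the set of vertices with label $a$, and let $Z=\bigcup_aZ_a$.

For each $S$ and $j$, split $S^\circ\cap V_j$ into sets of size $s$ and a remainder of size less than $s$. The sets of size $s$ are the \emph{atoms of $S$ of class $j$}. Atoms of different sets $S$ are regarded as distinct.

For $U\subseteq R$, call $S$ \emph{poor for $U$} if $|S^\circ\cap U|<c_Sr/\ell^3$. Put $\pi^U(u)=\sum_{S\text{ poor for }U}\pi(S,u)$.

\begin{lemma}\label{lem:sample}
There is a distribution on labelings under which the following always hold.
\begin{enumerate}
\item[(L1)] Each $Z_a$ is $\ell$-balanced.
\item[(L2)] For every $j$ and every family $\cF$ of atoms of class $j$, with union $U$,
$$\pi(Z\cap U)\ge\rho\,\pi(U)-2^jd^{2/5}|\cF|,\qquad \pi^U(Z\cap U)\le\rho\,\pi^U(U)+2^jd^{2/5}|\cF|.$$
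\item[(L3)] For every $j$ and every family $\cF$ of atoms of classes at least $j$, with union $U$, let $Y$ be the set of edges between $U$ and $V_{\ge j}\setminus U$. Then at most $16C\ell\sigma\rho|Y|+d^{2/5}|\cF|$ edges of $Y$ have both ends in the same $Z_a$.
\end{enumerate}
Moreover, any $h$ given vertices receive $h$ given labels with probability at most $(2\sigma)^h$.
\end{lemma}
\begin{proof}
Call two atoms \emph{adjacent} if some member of $\cS$ meets both. Each vertex lies in at most $2Cd$ atoms, so each atom is adjacent to at most $s\cdot2Cd\cdot Cd\cdot2Cd\le d^4$ others.

No member of $\cS$ meets two different components of a family $\cF$. In particular, the unions of the components are disjoint and have no edges between them. So each inequality in (L2) and (L3) is the sum of the corresponding inequalities for the components, and it suffices to treat connected families.

We define three types of bad events. Each event has a \emph{size}.

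\emph{First type (size $1$).} For each $S$ and $a$, we have the event $|S\cap Z_a|>c_S\ell$. By Proposition~\ref{prop:typical}, the mean of $|S\cap Z_a|$ is at most $(1-\eta/2)c_S\ell$. By the Chernoff bound, the event has probability $e^{-\Omega(\ell)}$.

\emph{Second type (size $f$).} For each connected family $\cF$ of $f$ atoms of a single class $j$, we have the event that (L2) fails. Each left side in (L2) is a sum of at most $sf$ independent terms in $[0,2^j]$. By Hoeffding's inequality, the event has probability at most $2\exp(-d^{3/10}f)$.

\emph{Third type (size $f$).} Consider a connected family $\cF$ of $f$ atoms and an edge set $Y$ arising from it in (L3). As $j$ varies there are at most $fd^2$ such sets. The event is that $Y$ contains a matching of $q=\lceil8\sigma\rho|Y|+d^{3/10}f\rceil$ edges, each having equal labels at its ends. Its probability is at most $(\sigma\rho|Y|)^q/q!\le e^{-q}$.

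Under (L1), each $\Gamma[Z_a]$ has maximum degree at most $C\ell$. So if an event of the third type is avoided, at most $2C\ell(q-1)$ edges of its set $Y$ have equal labels. Thus avoiding all the bad events gives (L1)--(L3).

An event of size $f$ has probability $e^{-\Omega(\ell f)}$ and involves at most $fd^2$ variables. At most $(ed^4)^f$ connected families of $f$ atoms contain a given atom. Hence each variable is involved in at most $d^{10f}$ events of size $f$. Set $\mu(B)=d^{-14f}$ for events $B$ of size $f$. The sum of $\mu$ over the events involving a given variable is then at most $d^{-3}$. Therefore
$$\theta(B)\le e^{-\Omega(\ell f)}e^{f/d}\le\mu(B),$$
and Theorem~\ref{thm:mt} applies. An event $E$ prescribing $h$ labels has $\theta(E)\le\sigma^he^{h/d^3}\le(2\sigma)^h$.
\end{proof}

\section{The intermediate states remain typical}\label{sec:round}

Fix a labeling that satisfies (L1)--(L3). Let $I_a$ be an independent subset of $Z_a$ of maximum price, and let $A=\bigcup_aI_a$.

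\subsection{Global optimality gives local bounds}

\begin{lemma}\label{lem:exchange}
For every $U\subseteq R$,
$$\ell\,\pi(A\cap U)\ \ge\ \pi(Z\cap U)-\sum_a\ \sum_{u\in Z_a\cap U}\ \sum_{v\in (N(u)\cap Z_a)\setminus U}\min(\pi(u),\pi(v)).$$
\end{lemma}
\begin{proof}
Fix $a$. For $u\in Z_a\cap U$, put $\pi'(u)=\max\{0,\ \pi(u)-\pi((N(u)\cap Z_a)\setminus U)\}$. By (L1) and (A3), there is an independent set $J\subseteq Z_a\cap U$ with $\pi'(J)\ge\pi'(Z_a\cap U)/\ell$. We may assume that $\pi'$ is positive on $J$.

The set $J\cup(I_a\setminus(U\cup N(J)))$ is independent, and its price is at least $\pi'(J)+\pi(I_a\setminus U)$. By the choice of $I_a$, we get $\pi(I_a\cap U)\ge\pi'(J)$. Finally, $\pi'(u)\ge\pi(u)-\sum_v\min(\pi(u),\pi(v))$, where $v$ ranges over $(N(u)\cap Z_a)\setminus U$. Now sum over $a$.
\end{proof}

For $T\subseteq R$ and $\cT\subseteq\cS$, we measure boundaries by
$$
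\partial(T)=\frac1d\sum_{u\in T}\sum_{v\in N(u)\setminus T}\min(\pi(u),\pi(v)),\qquad
\kappa(\cT,T)=\pi(\cT,R\setminus T)+\pi(\cS\setminus\cT,T)+\partial(T).
$$
The next result shows that a family with small boundary loses about as much to $A$ as it would to a random set of density $\rho/\ell$.

\begin{proposition}\label{prop:closed}
For all $\cT\subseteq\cS$ and $T\subseteq R$,
$$\pi(\cT,A)\ \ge\ \frac\rho\ell\Bigl(\pi(\cT,R)-O(1/\ell)\,\nu(\cT)-O(\ell^9)\,\kappa(\cT,T)\Bigr).$$
\end{proposition}
\begin{proof}
Write $\nu=\nu(\cT)$ and $\kappa=\kappa(\cT,T)$. We first prove a bound in terms of an arbitrary family of atoms, and then choose the family at random.

Let $\cF$ be a family of atoms with union $U$. Let $\|\cF\|$ be the sum of $2^j$ over its atoms, where $j$ is the class of the atom. Put $\delta=\kappa+\pi(U\triangle T)$. Directly from the definitions,
\begin{equation}\label{eq:three}
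\pi(U)\ge\pi(\cT,R)-\delta,\qquad \partial(U)\le C\delta,\qquad \pi(\cS\setminus\cT,U)\le\delta .
\end{equation}

\emph{The price removed from $U$.} For any vertices $u,v$, the sum of $2^j$ over those $j$ with $u,v\in V_{\ge j}$ lies between $\min(\pi(u),\pi(v))$ and four times this value. Apply (L3) to the atoms of $\cF$ of classes at least $j$, multiply by $2^j$, and sum over $j$. This bounds the triple sum in Lemma~\ref{lem:exchange} by
$$64C\ell\sigma\rho d\,\partial(U)+2d^{2/5}\|\cF\|\le O(\ell^2)\rho\delta+2d^{2/5}\|\cF\|.$$
By (L2), applied to each class, $\pi(Z\cap U)\ge\rho\pi(U)-d^{2/5}\|\cF\|$. Hence
\begin{equation}\label{eq:gain}
\pi(A\cap U)\ge\frac\rho\ell\bigl(\pi(\cT,R)-O(\ell^2)\delta\bigr)-3d^{2/5}\|\cF\|.
\end{equation}

\emph{The part of this price that does not belong to $\cT$.} Put $U_j=U\cap V_j$. If $S$ is not poor for $U_j$, then (L1) and (P1) give
$$\pi(S,Z)\le2w_Sc_S\ell M\le8\ell^3\rho\,\pi(S,U_j).$$
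For the poor sets we use (L2). By (P1) and (P3), each $S\in\cT$ contributes $O(\nu_S/\ell^2)$ to $\sum_j\pi^{U_j}(U_j)$. By (\ref{eq:three}), the sets outside $\cT$ contribute at most $\delta$ in total. Adding the two cases over all $j$,
\begin{equation}\label{eq:leak}
\pi(\cS\setminus\cT,Z\cap U)\le8\ell^3\rho\delta+\rho\bigl(\delta+O(\nu/\ell^2)\bigr)+d^{2/5}\|\cF\|.
\end{equation}
Since $A\subseteq Z$, subtracting (\ref{eq:leak}) from (\ref{eq:gain}) gives
\begin{equation}\label{eq:anyF}
\pi(\cT,A)\ge\frac\rho\ell\bigl(\pi(\cT,R)-O(\nu/\ell)-O(\ell^4)\delta\bigr)-4d^{2/5}\|\cF\|.
\end{equation}

\emph{Choosing $\cF$.} Let $L=\ell^5$. For each $S\in\cT$, include each atom of $S$ independently, with probability $\min(1,Lw_S/2^j)$ if its class is $j$. Since $S$ has at most $2c_Sr/s$ atoms, $\bE\|\cF\|\le2L\nu/s$. So the last term of (\ref{eq:anyF}) has expectation $o(\rho\nu/\ell^2)$. By (P1),
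$$\bE\,\pi(U\setminus T)\le\sum_{S\in\cT}Lw_S|S^\circ\setminus T|\le2L\kappa.$$

For $u\in T$ of positive price, let $b_u$ be the sum of $\pi(S,u)$ over those $S\in\cT$ that have an atom containing $u$. By (P1), $P(u\notin U)\le\exp(-Lb_u/(4\pi(u)))$. Therefore
$$\pi(u)P(u\notin U)\le\pi(u)-b_u+b_ue^{-Lb_u/(4\pi(u))}\le\pi(u)-b_u+2\pi(u)/L.$$
By (P3), the atoms of $S$ miss only $O(\ell s)$ elements of $S^\circ$. So the sum of $\pi(u)-b_u$ over these $u$ is at most $\kappa+\nu/L$. Also $\pi(T)\le\nu+\kappa$. It follows that $\bE\,\delta=O(L\kappa+\nu/L)$. Taking expectations in (\ref{eq:anyF}) completes the proof.
\end{proof}

\subsection{One round}

\begin{proposition}\label{prop:round}
The set $R\setminus A$ is $r'$-typical, where $r'=r-(1-2\eta)M$.
\end{proposition}
\begin{proof}
Let $z\ge0$ be supported on $R\setminus A$, with $|z|=1$. Write $\Phi=\Phi_r(z)$ and $\mathcal D=1-\Phi-\Psi(z)$. Since $R$ is $r$-typical, $\mathcal D\ge0$. Put $\tau=\ell M/r=O(\ell^{-23})$, so that $\rho=(1-\eta)\tau$. We must show that
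\begin{equation}\label{eq:goal}
\mathcal D\ \ge\ \Phi_{r'}(z)-\Phi=\bigl((r/r')^\ell-1\bigr)\Phi=(1-2\eta+o(1))\,\tau\Phi .
\end{equation}
This is clear if $\mathcal D\ge\tau$, since $\Phi\le1$. So assume $\mathcal D<\tau$. Then $\Phi\ge1/2$, since $\Psi(z)\le1/4$.

Put $\phi_u=z_u/W_u$. Let $\bE_S$ denote expectation over $u\in S$ with probabilities $x_{Su}$, and put $\psi_S=(\bE_S\,\phi^{1/p})^p$. Then
$$\Phi=\sum_S\nu_S\psi_S,\qquad \Psi(z)=\sum_{uv}2a_{uv}\sqrt{\phi_u\phi_v},$$
where $uv$ ranges over the edges of $\Gamma[R]$. Multiplying (\ref{eq:cert}) by $\phi_u$ and summing gives
\begin{equation}\label{eq:mass}
1\ge\sum_S\nu_S\bE_S\phi+\sum_{uv}a_{uv}(\phi_u+\phi_v).
\end{equation}
Subtracting $\Phi+\Psi(z)$, we obtain
\begin{equation}\label{eq:defect}
\mathcal D\ge\sum_S\nu_S(\bE_S\phi-\psi_S)+\sum_{uv}a_{uv}\bigl(\sqrt{\phi_u}-\sqrt{\phi_v}\bigr)^2.
\end{equation}
Every term on the right is nonnegative.

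\emph{The level sets have small boundary.} The power mean inequality gives $\sqrt{\psi_S}\le\bE_S\sqrt\phi$. Hence $\bE_S(\sqrt\phi-\sqrt{\psi_S})^2\le\bE_S\phi-\psi_S$. By Cauchy--Schwarz,
$$\bE_S|\phi-\psi_S|\le2\sqrt{(\bE_S\phi-\psi_S)\,\bE_S\phi}.$$
Applying Cauchy--Schwarz again, with (\ref{eq:mass}) and (\ref{eq:defect}), we get
\begin{equation}\label{eq:l1}
\sum_{S,u}\pi(S,u)|\phi_u-\psi_S|\le2\sqrt{\mathcal D},\qquad \sum_{uv}a_{uv}|\phi_u-\phi_v|\le\sqrt{2\mathcal D}.
\end{equation}
For $\lambda>0$, let $\cT_\lambda=\{S:\psi_S>\lambda\}$ and $T_\lambda=\{u:\phi_u>\lambda\}$. By (P2), $\min(\pi(u),\pi(v))/d\le4Ca_{uv}$. So (\ref{eq:l1}) yields
$$\int_0^\infty\kappa(\cT_\lambda,T_\lambda)\,d\lambda=O(\sqrt{\mathcal D})=O(\ell^{-11}).$$

\emph{The level sets lose their share.} By (\ref{eq:l1}) and (P2),
$$\sum_S\psi_S\pi(S,R)\ge\sum_u\pi(u)\phi_u-o(1)\ge\sum_S\nu_S\bE_S\phi-o(1)\ge\Phi-o(1).$$
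Now integrate Proposition~\ref{prop:closed} over the pairs $(\cT_\lambda,T_\lambda)$. Since $\int_0^\infty\nu(\cT_\lambda)\,d\lambda=\Phi\le1$, this gives
\begin{equation}\label{eq:served}
\sum_S\psi_S\pi(S,A)\ge\frac\rho\ell\,(\Phi-o(1)).
\end{equation}

Finally, let $y_S=\sum_{u\in S\cap A}x_{Su}$. As $\phi$ vanishes on $A$, H\"older's inequality gives $\psi_S\le(1-y_S)^\ell\,\bE_S\phi$. Hence $\bE_S\phi-\psi_S\ge\ell y_S\psi_S$. Also $\nu_Sy_S\ge\pi(S,A)$. So (\ref{eq:defect}) and (\ref{eq:served}) imply
$$\mathcal D\ge\rho(\Phi-o(1))=(1-\eta-o(1))\,\tau\Phi.$$
This proves (\ref{eq:goal}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

Start with $R=V$ and $r=d$. While $r\ge\eta d$, draw a labeling from Lemma~\ref{lem:sample}, give $M$ new colors to $I_1,\dots,I_M$, and replace $(R,r)$ by $(R\setminus A,r')$. By Propositions~\ref{prop:typical} and~\ref{prop:round}, $R$ is always $r$-typical. Since $r$ stays positive, these rounds use at most $d/(1-2\eta)\le(1+3\eta)d$ colors.

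At the end, Proposition~\ref{prop:typical} shows that each closed neighborhood contains at most $2C\eta d$ vertices of $R$. Color $R$ greedily from a palette of $\lceil4C\eta d\rceil$ new colors, giving each vertex a uniformly random available color. The total number of colors is at most $(1+3\eta+5C\eta)d\le(1+\epsilon)d$. \qed

\section{Example: strong coloring}\label{sec:strong}

\begin{theorem}[\cite{abz}]\label{thm:abz}
Let $\Delta\ge1$ be an integer. Adding vertex-disjoint cliques of size at most $2\Delta$ to a graph of maximum degree at most $\Delta$ gives a graph with $\chi_f\le2\Delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $\Gamma$ be obtained from $G$ by making each block a clique. Let $\cS$ consist of the blocks, with capacity $1$, and the open neighborhoods $N_G(v)$, with capacity $1/2$. Then (A1) and (A2) hold with $d=b$ and $C=2$. Condition (A3) is Theorem~\ref{thm:abz} with $\Delta=m/2$. Apply Theorem~\ref{thm:main}.
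\end{proof}

\section{The Alon--Kim conjecture}\label{sec:ak}

The notation in this section is independent of Sections~\ref{sec:states}--\ref{sec:round}. Put $\alpha=t-1+1/t$. We need the following fractional statement.

\begin{theorem}\label{thm:frac}
Let $k\ge t\ge1$ and $\epsilon\in(0,1)$, and let $m$ be sufficiently large. Every $k$-uniform $t$-simple hypergraph $H$ of maximum degree at most $m$, with nonnegative edge weights $w$, has a matching of weight at least $(1-\epsilon)w(H)/(\alpha m)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ak}]
Let $\Gamma$ be the line graph of $H$. For each vertex of $H$, put the set of edges containing it into $\cS$, with capacity $1/(\alpha+\epsilon/2)$. Conditions (A1) and (A2) hold with $d=\lceil(\alpha+\epsilon/2)D\rceil$ and $C=k+\epsilon$. Condition (A3) follows from Theorem~\ref{thm:frac} with a smaller $\epsilon$, since subhypergraphs of $H$ are $t$-simple. Now apply Theorem~\ref{thm:main}, also with a smaller $\epsilon$.
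\end{proof}

To prove Theorem~\ref{thm:frac}, we split most edges into \emph{pieces} of size at most $t$ that have small codegrees with one another. We select disjoint pieces, losing a factor $\alpha$, and then reassemble them into edges.

The selection uses the extreme-point argument of \cite{fks,chan-lau}, in the packing form of \cite{pp}. The extra difficulty is to preserve the nonlinear quantities needed for reassembly; a related concern appears in \cite{bansal}. The reassembly uses the following theorem.

\begin{theorem}[\cite{ps,kahn-list}]\label{thm:ps}
For all $k$ and $\eta>0$ there is $\delta>0$ such that the following holds for large $D$. A hypergraph with edges of size at most $k$, degrees at most $D$, and pairwise codegrees at most $\delta D$ has $\chi'\le(1+\eta)D$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
By adding a private vertex to each edge, we may assume that $k>t$.

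\smallskip\noindent\textbf{Reduction to bounded weights.}
Let $B=k/\epsilon$ and $q=\lceil1/\epsilon\rceil$. Divide the positive weights into ranges $[B^i,B^{i+1})$. Delete the ranges in the lightest residue class of $i$ modulo $q$, which loses at most $\epsilon w(H)$. The remaining edges form groups. Weights within a group differ by a factor at most $\Lambda=B^q$, and weights in different groups differ by a factor at least $B$.

Suppose the theorem holds for weights in $[1,\Lambda]$. Apply it to each group in decreasing order of weight, using only the edges disjoint from those already chosen. A chosen edge $e$ blocks weight at most $kmw_e/B=\epsilon mw_e$ in later groups. So the final weight $W$ satisfies
$$\alpha mW\ge(1-\epsilon)\bigl((1-\epsilon)w(H)-\epsilon mW\bigr).$$
This gives the theorem with $3\epsilon$ in place of $\epsilon$. We may therefore assume that all weights lie in $[1,\Lambda]$.

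Put $N=|E(H)|/m\le w(H)/m$. Choose $\eta$ small in terms of $k,\epsilon,\Lambda$. Then choose $\gamma_0>\gamma_1>\dots>\gamma_{\lceil2^k/\eta\rceil}$, each sufficiently small in terms of all the earlier constants.

\smallskip\noindent\textbf{Pieces.}
The \emph{degree} of a vertex set is the number of edges of $H$ containing it. Each edge has fewer than $2^k$ nonempty subsets. So for some $i$, at most $\eta|E(H)|$ edges have a nonempty subset with degree in $[\gamma_{i+1}m,\gamma_im)$. Discard these edges, and put $\gamma=\gamma_i$ and $\gamma'=\gamma_{i+1}$. The constants in $O_\gamma(\cdot)$ may depend on $\gamma$ and the earlier constants, but not on $\gamma'$, $m$ or $H$.

Let $\cQ$ be the family of nonempty sets of degree at least $\gamma m$. For large $m$, these sets have size at most $t$, because $H$ is $t$-simple. Each vertex lies in at most $2^k/\gamma$ of them, and $|\cQ|\le2^kN/\gamma$.

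Next discard every remaining edge that contains two intersecting members of $\cQ$ whose union is not in $\cQ$. There are $O_\gamma(N)$ such unions, each of degree less than $\gamma'm$. So this discards at most $\eta|E(H)|$ edges.

Let $E'$ be the set of edges that are left. The \emph{pieces} of $e\in E'$ are its maximal subsets in $\cQ$. They are pairwise disjoint, and the union of any two has degree less than $\gamma'm$. A vertex of $e$ outside its pieces also has degree less than $\gamma'm$.

Let $n_Q$ be the number of edges in $E'$ that have $Q$ as a piece, and put $y_Q=(1-\eta)n_Q/m+\gamma^2$. The vector $y$ lies in the polytope
$$\mathcal P=\Bigl\{z\in[0,\infty)^{\cQ}:\ \sum_{Q\ni v}z_Q\le1\text{ for all vertices }v\Bigr\}.$$

\smallskip\noindent\textbf{A nearly linear objective.}
Define the following polynomials, where $e$ ranges over $E'$ and the products range over the pieces of $e$:
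$$
\xi_e(z)=\frac{1-\eta}m\prod_{Q'}\frac{z_{Q'}}{y_{Q'}},\qquad
L_Q(z)=\frac{1-\eta}m\sum_{e\text{ with piece }Q}\ \prod_{Q'\ne Q}\frac{z_{Q'}}{y_{Q'}},
$$
$$
G(z)=\sum_{e}w_e\xi_e(z)-\gamma^{-6}\sum_{Q\in\cQ}\bigl(L_Q(z)-L_Q(y)\bigr)^2.
$$
Note that $L_Q(y)\le y_Q$ and $G(y)\ge w(H)/m-3\eta\Lambda N$. The polynomial $G$ has degree at most $2k$, and we claim:
\begin{enumerate}
\item[(G1)] The monomials divisible by a given $z_Q$ have total absolute coefficient $O_\gamma(1)$.
\item[(G2)] The monomials divisible by a given $z_Qz_{Q'}$, with $Q=Q'$ allowed, have total absolute coefficient $O_\gamma(\gamma')$.
\end{enumerate}
Indeed, each nonconstant term arises in one of two ways. It may come from one edge, with coefficient $O_\gamma(1/m)$. Or it may come from two edges with a specified common piece $Q''$, with coefficient $O_\gamma(1/m^2)$; the variable of $Q''$ is then omitted. The degree bound gives (G1). For (G2), suppose first that $z_Q$ and $z_{Q'}$ come from the same edge. There are fewer than $\gamma'm$ choices for that edge. Otherwise, choose the edge containing $Q$, and then $Q''$. This leaves fewer than $\gamma'm$ choices for the edge containing $Q'\cup Q''$.

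\smallskip\noindent\textbf{A nearly extreme point.}
Let $z^*$ maximize $G(z)+\gamma^2\sum_Qz_Q^2$ over $\mathcal P$. Since $\gamma^2|\cQ|\le\eta N$, we have $G(z^*)\ge G(y)-\eta N$.

Let $K$ be the space of linear dependencies among the incidence vectors of the sets in the support of $z^*$. We can move from $z^*$ in both directions along any vector of $K$ without leaving $\mathcal P$. So the Hessian of $G$ at $z^*$ has at least $\dim K$ eigenvalues that are at most $-2\gamma^2$. By (G1) and (G2), the sum of the squares of its entries is $O_\gamma(\gamma'N)$. Hence $\dim K=O_\gamma(\gamma'N)$. Delete $\dim K$ sets from the support to obtain a family $\cQ_1$ whose incidence vectors are linearly independent.

Given $\cQ_i$, let \emph{layer $i$} consist of those $Q\in\cQ_i$ with
\begin{equation}\label{eq:layer}
\sum_{Q'\in\cQ_i:\ Q'\cap Q\ne\emptyset}z^*_{Q'}\le\alpha,
\end{equation}
and let $\cQ_{i+1}$ be the rest of $\cQ_i$. We claim that layer $i$ has at least $|\cQ_i|/t^2$ members.

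By linear independence, $\cQ_i$ covers at least $|\cQ_i|$ vertices. So the covered vertices lie in at most $t$ members on average, and at least a $1/t$ fraction of them lie in at most $t$ members. At such a vertex, take a member $Q$ for which $z^*_Q$ is largest. The left side of (\ref{eq:layer}) is then at most
$$\min(1,tz^*_Q)+(t-1)(1-z^*_Q)\le\alpha.$$
Each $Q$ is taken by at most $t$ vertices, which proves the claim.

Let $z^\circ$ agree with $z^*$ on the first $h$ layers and vanish elsewhere. The two vectors differ in at most $(1-t^{-2})^h|\cQ|+\dim K$ coordinates. By (G1), we may choose $h=O_\gamma(1)$ so that $G(z^\circ)\ge G(y)-2\eta N$.

\smallskip\noindent\textbf{Selecting disjoint pieces.}
The intersection graph of $\cQ$ has maximum degree $O_\gamma(1)$. So each layer splits into $O_\gamma(1)$ families of pairwise disjoint sets. Process the layers in the order $h,\dots,1$, one such family at a time.

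Call $Q$ \emph{free} if it meets no previously selected set. If $Q$ is free, select it with probability $z^\circ_Q/(\alpha P(Q\text{ free}))$, using a fresh coin. By induction, each $Q$ is selected with probability exactly $z^\circ_Q/\alpha$. The rule is valid, because (\ref{eq:layer}) and the union bound give $P(Q\text{ free})\ge z^\circ_Q/\alpha$.

Let $X$ be $\alpha$ times the indicator vector of the selected sets, so that $\bE X=z^\circ$. Each $X_Q$ depends only on the coins within distance $O_\gamma(1)$ of $Q$ in the intersection graph. It therefore shares coins with $O_\gamma(1)$ coordinates.

A monomial in which no two factors share a coin has expectation equal to its value at $z^\circ$. By (G2), the other monomials have total absolute coefficient $O_\gamma(\gamma'N)$. So we may fix an outcome with
$$G(X)\ge G(y)-3\eta N.$$

\smallskip\noindent\textbf{Reassembling the edges.}
Put $x_e=\xi_e(X)/\alpha$, and keep only the edges with $x_e>0$. Each of these consists of selected pieces, together with vertices that lie in no member of $\cQ$. Contract each selected piece to a single node. This does not change which edges intersect.

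The $x$-load on any pair of nodes is $O_\gamma(\gamma')$, and so is the load on any uncontracted vertex. Put $\Delta_Q=|L_Q(X)-L_Q(y)|$. The load on a selected piece $Q$ is
$$L_Q(X)/y_Q\le1+\Delta_Q/\gamma^2.$$
Decrease $x$ until all loads are at most $1$. This loses weight at most $\Lambda\sum_Q\Delta_Q/\gamma^2$. Since $\alpha\Lambda\Delta_Q/\gamma^2\le\gamma^{-6}\Delta_Q^2+\alpha^2\Lambda^2\gamma^2$, the resulting fractional matching satisfies
$$\alpha\sum_ew_ex_e\ \ge\ G(X)-\alpha^2\Lambda^2\gamma^2|\cQ|\ \ge\ \bigl(1-(3\Lambda+4)\eta\bigr)\frac{w(H)}m.$$

Finally, take $\lfloor Dx_e\rfloor$ copies of each contracted edge, apply Theorem~\ref{thm:ps}, and choose the heaviest color class. Letting $D\to\infty$ gives a matching of weight at least $\sum_ew_ex_e/(1+\eta)$. For small $\eta$, this proves the theorem.
\end{proof}

\section{Entropy of the coloring}\label{sec:entropy}

Harris \& Srinivasan \cite{hs} use the MT-distribution to bound the entropy, and hence the number, of solutions. Their argument survives the optimization in step 3, because a vertex can only receive the color for which it was sampled.

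\begin{theorem}
Under the hypotheses of Theorem~\ref{thm:main}, the coloring of Section~\ref{sec:finish} gives any $h$ prescribed vertices $h$ prescribed colors with probability at most $((\ln^3d)/d)^h$. Hence its min-entropy is at least $|V|(\ln d-3\ln\ln d)$, and $\Gamma$ has at least $(d/\ln^3d)^{|V|}$ proper colorings from a palette of $\lfloor(1+\epsilon)d\rfloor$ colors.
\end{theorem}
\begin{proof}
Each color belongs either to a predetermined round or to the final greedy stage. Suppose that $h'$ of the prescriptions concern a given round. Conditioned on the past, they all hold with probability at most $(2\sigma)^{h'}\le(2\ell/(\eta d))^{h'}$, by Lemma~\ref{lem:sample}. In the greedy stage, each vertex has at least $2C\eta d$ available colors. Multiplying these bounds gives the first claim, and taking $h=|V|$ gives the others.
\end{proof}

\end{document}
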